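\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.06in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbf{C}}
\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\BR}{\mathbf{R}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\BP}{\mathbf{P}}
\newcommand{\Sieg}{\mathfrak{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\title[The codimension of the Andreotti--Mayer loci]
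{The codimension of the Andreotti--Mayer loci in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_{g,k}\subset\cA_g$ be the locus of complex principally polarized abelian varieties whose theta divisor has a singular locus of dimension at least $k$. For $g\geq 5000$ and every $1\leq k\leq g-2$, we prove that $N_{g,k}$ has codimension exactly $g-1$, and that the products with an elliptic curve form its only component of that codimension. For $k=1$, the lower bounds of Mumford and of Ciliberto--van der Geer do not grow with $g$. The main step is to show that a family of simple abelian varieties whose theta divisors have non-isolated singularities has codimension greater than $g^{4/3}/17$. We do this by following the Fourier expansions of theta functions through a long sequence of rank-one degenerations.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
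\tableofcontents

\section{Introduction}

This article determines, in large dimension, how many conditions it takes for a theta divisor to acquire a non-isolated singularity. The objects in question are the \emph{Andreotti--Mayer loci}
\[N_{g,k}=\{(A,\Theta)\in\cA_g:\dim\Sing\Theta\geq k\}\]
in the moduli space $\cA_g$ of complex principally polarized abelian varieties \cite{AM}. The locus $N_{g,0}$ is a divisor \cite{Be}, and $N_{g,g-1}$ is empty. The problem of finding the codimension of the loci in between is raised in \cite[\S1]{CvdG08} and \cite[\S3]{GH}.

\subsection{Two simple illustrations}\label{illus}
If $A$ is the product of an elliptic curve and $(B,\Theta_B)\in\cA_{g-1}$, then its theta divisor is singular along $\{0\}\times\Theta_B$. These products form a subvariety of codimension $g-1$, which we denote by $\cA_1\times\cA_{g-1}$. It lies in $N_{g,k}$ for all $k\leq g-2$. The difficulty is therefore to bound the codimension from below.

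Here is the source of our lower bound, in its simplest form. Suppose that $\Theta$ is singular along a curve as the period matrix $\tau$ moves in a subvariety $N$. At each point of the curve, the derivative of the theta function in $\tau$ is conormal to $N$. We want to show that these covectors span a large space. Near a rank-one cusp there is a Fourier expansion
\[\theta=\theta'(z')+q\bigl(x\,\theta_++x^{-1}\theta_-\bigr)+O(q^4),\qquad \theta_\pm=\theta'(z'\pm b),\]
where $\theta'$ is a theta function in $g-1$ variables with period matrix $\tau'$. Imagine that $x$ stays away from $0$ and $\infty$ on the curve as $q\to0$. The equation $\partial\theta/\partial x=0$ gives $x^2=\theta_-/\theta_+$ in the limit. The derivative of $\theta$ with respect to $b$, in a direction $v$, then has leading coefficient
\begin{equation}\label{model}
\sqrt{\theta_+\theta_-}\;\partial_v\log(\theta_+/\theta_-).
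\end{equation}
These functions tend to have poles, while the derivatives in $\tau'$ do not. So one degeneration can account for a number of independent covectors proportional to $g$, and we may hope to repeat it many times.

\subsection{The main results}

\begin{theorem}\label{thmA}
Let $g\geq5000$ and $1\leq k\leq g-2$. Then $N_{g,k}$ has codimension $g-1$ in $\cA_g$, and $\cA_1\times\cA_{g-1}$ is its only irreducible component of that codimension.
\end{theorem}

\begin{theorem}\label{thmB}
Let $g\geq5000$, and let $N\subset N_{g,1}$ be an irreducible subvariety whose very general member is simple. Then
\[\codim_{\cA_g}N>\frac{g^{4/3}}{17}>g.\]
\end{theorem}

Some restriction on $g$ is necessary in Theorem~\ref{thmA}, since the Jacobians of genus five form a component of $N_{5,1}$ of codimension $3$. We have not optimized the number $5000$, and we do not settle the problem below it.

\subsection{The plan of the proof}\label{plan}
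A degeneration need not behave as in \S\ref{illus}. The limit of a singular curve may instead be a curve along which several translates of a divisor have dependent differentials. We therefore work with such configurations from the start, and call them \emph{tangencies} (Definition~\ref{deftan}). The proof has three parts.
\begin{enumerate}
\item[(I)] A Hodge generic family of small codimension in $N_{g,1}$ produces a tangency on a \emph{generic} abelian variety of dimension close to $g$.
\item[(II)] A tangency in dimension $e$ degenerates to a tangency in dimension $e-1$. The Fourier expansion leaves only four possibilities for the limit.
\item[(III)] In the first possibility the number of translates goes up by one. The other three can occur only rarely, because of functions like \eqref{model} or because an extra translate contains the limit. After many steps there are more translates than generic position allows.
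\end{enumerate}

\subsection{Why leave the principally polarized setting?}
It is hard to control how an unknown subvariety of $\cA_g$ meets the boundary, and (II) requires about $3g/4$ successive degenerations. Part (I) removes this problem. We find a member of the family that is isogenous to $X\times Y$, where $X$ is small and $Y$ is generic of type $(1,\dots,1,p)$. We may then degenerate $Y$ in any way we like. The cost is that we know nothing about $p$, or about what happens to $X$. Accordingly, all our estimates are independent of $p$, and we retain from $X$ only the family of divisors on $Y$ that it parametrizes.

\subsection{Relationship to the work of Mumford and Ciliberto--van der Geer}
Mumford \cite{Mu83} proved that $\codim N_{g,1}\geq2$. Ciliberto and van der Geer \cite{CvdG00} proved that $\codim N_{g,k}\geq k+2$ for $1\leq k\leq g-3$, with an improvement to $k+3$ for $k>g/3$ and $g\geq5$. In \cite{CvdG08} they conjectured the bound $\binom{k+2}{2}$ for components whose general member has endomorphism ring $\BZ$. They proved the case $k=1$, where equality occurs only for $g=4,5$. For fixed $k$, neither these bounds nor the conjectured one grows with $g$. Theorem~\ref{thmA} confirms the expectation, recorded in \cite[\S3]{GH}, that $N_{g,1}$ has high codimension.

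At the other end of the range, the loci are known explicitly. The case $k=g-2$ is due to Ein--Lazarsfeld \cite{EL}. The case $k=g-3$ is due to Meng--Popa \cite{MP} and Huang--Jiang \cite{HJ}, who build on \cite{Chen}.

Several of our tools are borrowed. Conormal vectors attached to singular points go back to \cite{AM}. Rank-one degenerations, and the tangentially degenerate translates that they produce, are used in \cite{Mu83,CvdG08}. Theta divisors on quotients of $X\times Y$ were studied by Debarre \cite{De88}. The use of the Ax--Schanuel theorem \cite{MPT} to find non-simple members of a family is due to Eterovi\'c--Scanlon \cite{ES} and Khelifa--Urbanik \cite{KU}. Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST} used it to make a factor of such a member move freely, as we do.

\subsection{Organization}
Sections \ref{notation} and \ref{recap} fix notation and recall classical facts. Section~\ref{tangencies} defines tangencies and states the estimate behind both theorems. Section~\ref{degen} carries out (II). Sections \ref{translates} and \ref{count} carry out (III). Section~\ref{final} carries out (I) and deduces the theorems. Two auxiliary lemmas are proved in the appendix.

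\section{Notation}\label{notation}
All varieties are complex, and subvarieties are irreducible.
\begin{itemize}
\item $\Sieg_e$ is the Siegel upper half-space of degree $e$, and $\Delta$ is a small disc around $0$.
\item $p\geq1$ is an integer, and $H$ is the space of functions $\BZ/p\BZ\to\BC$. We use the same letter for a nonzero $s\in H$ and its class in $\BP(H)$.
\item For $\tau\in\Sieg_e$, $z\in\BC^e$ and $s\in H$, we put
\[\theta_s(\tau,z)=\sum_{u\in\BZ^e}s(u_1)\exp\bigl(\pi i\,u^\top\tau u+2\pi i\,u^\top z\bigr).\]
We often omit $\tau$. The symbol $\nabla$ denotes the gradient in $z$.
\item $E_\tau=\BC^e/(\BZ^e+\tau(p\BZ\oplus\BZ^{e-1}))$. The $\theta_s$ are the sections of a symmetric line bundle $M$ on $E_\tau$, of type $(1,\dots,1,p)$.
\item $\cM_e$ is a fine moduli space of the $E_\tau$, and $\cM_{e,n}$ parametrizes tuples $(E,a_1,\dots,a_n)$ with $E\in\cM_e$ and $a_i\in E$ (see \S\ref{moduli}).
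\item $F\subset\BC$ is a countable algebraically closed field over which the objects of \S\ref{moduli} are defined. A \emph{field} means an algebraically closed subfield of $\BC$ of finite transcendence degree over $F$. If $x$ is a complex point of a $K$-variety, then $K(x)$ is the smallest such field that contains $K$ and over which $x$ is defined.
\item The \emph{$K$-locus} of $x$ is the smallest closed $K$-subvariety containing $x$. Its codimension is the \emph{defect} $\df(x/K)$. We say that $x$ is \emph{generic over $K$} if its defect is zero, and \emph{generic} if it is generic over $F$.
\end{itemize}
Transcendence degrees add in towers. So if $m=(E,a_1,\dots,a_n)$ and $y\in E^r$, then
\begin{equation}\label{additive}
\df((m,y)/K)=\df(m/K)+\df(y/K(m)).
\end{equation}
We also use the following fact without comment. If a connected complex manifold maps holomorphically to a $K$-variety, then the $K$-Zariski closure of the image is irreducible, and it is the $K$-locus of the image of a very general point.

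\section{Recap of the classical theory}\label{recap}

\subsection{Moduli}\label{moduli}
We take $\cM_e$ to be the quotient of $\Sieg_e$ by a sufficiently small congruence subgroup. It is smooth and quasi-projective, and it carries a universal abelian scheme with fibers $E_\tau$. The $\theta_s$ transform by a factor that is independent of $s$, and $\theta_s(z)=0$ defines an algebraic divisor in the product of $\BP(H)$ with the universal abelian scheme \cite[Ch.~8]{BL}. We let $\cM_{e,n}$ be the $n$-th fibered power of that abelian scheme. A generic $E\in\cM_e$ is simple.

The translations preserving $M$ form a group $(\BZ/p\BZ)^2$. It acts on $\BP(H)$ by shifts and by multiplication by characters. This projective representation is irreducible and does not depend on $\tau$.

\subsection{The Fourier expansion at a rank-one cusp}\label{mumford}
Let $e\geq2$, and write
\[\tau=\begin{pmatrix}\tau'&b\\ b^\top&\sigma\end{pmatrix},\qquad z=(z',z_e),\qquad q=\exp(\pi i\sigma),\qquad x=\exp(2\pi iz_e).\]
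Collecting terms according to the last coordinate of $u$ gives
\begin{equation}\label{FJ}
\theta_s(\tau,z)=\sum_{j\in\BZ}q^{j^2}x^j\,\theta_s(\tau',z'+jb).
\end{equation}
Note that the same $s\in H$ appears on both sides.

Fix $\tau'$ and $b$, and put $q=t^\ell$ with $t\in\Delta-\{0\}$. Then $E_\tau$ is the quotient of a fixed $\BC^\times$-bundle over $E'=E_{\tau'}$ by the period $(z',x)\mapsto(z'+b,t^{2\ell}x)$. Mumford's model \cite{Mu72,Mu83} of this covering family is a manifold $R\to\Delta$ with local coordinates $(z',\,xt^{-j},\,t^{j+1}/x)$, $j\in\BZ$. Its central fiber is a chain of $\BP^1$-bundles $R_j\to E'$, and $R_j\cap R_{j+1}$ is a section of both bundles. The period maps $R_j$ to $R_{j+2\ell}$ and covers translation by $b$. The quotient of $R$ by the period is proper over $\Delta$.

The theta functions that embed the universal abelian scheme have expansions like \eqref{FJ}, so they are meromorphic on $R$. In particular, a family of subvarieties of $E_\tau$ whose equations are meromorphic at $t=0$ has analytic closure in this model.

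\subsection{Limits of conormal spaces}\label{conormal}
For a subvariety $P\subset\BP(H)$, let $\Lambda(P)\subset H\times H^*$ be the conormal space of the cone over $P$. It is the closure of the set of pairs $(s,\varphi)$ such that $s$ is a smooth point of the cone and $\varphi$ kills the tangent space at $s$. For a meromorphic family $P_t$, the limit of $\Lambda(P_t)$ at $t=0$ is a finite union of conormal spaces \cite{FKM,LT}. Hence the form $\varphi(ds)$ vanishes on the smooth locus of every subvariety of the limit (see \cite[\S1.3]{CG}).

\section{Tangencies, and statement of the main estimate}\label{tangencies}

\subsection{Definition of a tangency}

\begin{definition}\label{deftan}
A \emph{tangency} $(m,K,P,S)$ consists of
\begin{enumerate}
\item a generic point $m=(E,a_1,\dots,a_n)$ of $\cM_{e,n}$, with $e,n\geq1$;
\item a field $K$, and a closed subvariety $P\subset\BP(H)$ defined over $K$;
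\item a closed subvariety $S\subset P\times E$ whose projection to $E$ is not constant.
\end{enumerate}
We require the following at a general point $(s,z)\in S$. The point $s$ is smooth on $P$. The $n$ functions $\theta_s(z+a_i)$ vanish. Their differentials on $P\times E$ are linearly dependent, and no proper subset of them is.
\end{definition}

At such a point, the relation among the differentials is unique up to a scalar, and its coefficients $\lambda_i$ are all nonzero. Put
\[\Psi=\sum_{i=1}^n\lambda_i\,\theta_s(\tau,z+a_i).\]
The partial derivatives of $\Psi$ in $(\tau,a_1,\dots,a_n)$, with $s$, $z$ and $\lambda$ held fixed, are the coordinates of a covector $\eta(s,z)\in T_m^*\cM_{e,n}$. It is a combination of the conormal vectors of $n$ algebraic divisors, chosen to vanish along $P\times E$. So, up to a scalar, it is algebraic and independent of all lifts to universal covers.

The \emph{invariants} of a tangency are $e$, $n$, and
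\[c=\df(m/K),\qquad d=\dim S,\qquad w=\dim\operatorname{span}\{\eta(s,z):(s,z)\in S\text{ general}\}.\]
Informally, $c$ is the number of conditions that $P$ imposes on $m$.

\begin{lemma}\label{wc}
Every tangency has $w\leq c$.
\end{lemma}
\begin{proof}
Fix $(s,z)$ as above. Let $\mathcal Y$ be the $K$-locus of $(m,s,z)$, and let $\mathcal N$ be the $K$-locus of $m$. The map $\mathcal Y\to\mathcal N$ is a submersion at $(m,s,z)$. On $\mathcal Y$, the coordinate $s$ stays in $P$ and every $\theta_s(z+a_i)$ vanishes. So $d\Psi$ kills the tangent space of $\mathcal Y$, and $\eta(s,z)$ kills $T_m\mathcal N$. The latter space has codimension $c$ and does not depend on $(s,z)$.
\end{proof}

\subsection{Full statement of the estimate}

\begin{theorem}\label{estimate}
Consider a tangency with $\dim P\leq h$ and $c\leq c_0$. Let $f$ be an integer with $\max(h,3)\leq f\leq e$, and put $\beta=2c_0/(f-2)$. Then
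\[e\leq 2f+4h+2\beta(h+\beta+4)-5.\]
\end{theorem}

The proof occupies the next three sections.

\section{Degeneration of a tangency}\label{degen}

Throughout this section, $(m,K,P,S)$ is a tangency such that $S$ does not dominate $E$. In particular $e\geq2$. We construct a tangency $(m',K',P',S')$ in dimension $e-1$.

\subsection{Choice of an arc}\label{arc}
Choose a maximal subset of $K$ that is algebraically independent over $F(m)$, and let $K_0\subset K$ be the field that it generates. Then $m$ is generic over $K_0$, and $\trdeg(K/K_0)=c$.

Let $(\ell,\ell_1,\dots,\ell_n)$ be a sufficiently divisible positive multiple of $(2^{n+2},2,4,\dots,2^n)$. Then
\begin{equation}\label{sidon}
\ell_i\not\equiv\ell_j\quad\text{and}\quad 2\ell_i\not\equiv\ell_j+\ell_l\pmod{2\ell}\qquad\text{whenever } j,l\neq i.
\end{equation}
We will replace $t$ by a root of $t$ when needed. This multiplies all the exponents by one integer, and so preserves \eqref{sidon}.

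Define an arc $m(t)$ in $\cM_{e,n}$ by taking $\tau$ as in \S\ref{mumford}, with
\[q=t^\ell,\qquad a_i=(a_i',\alpha_i),\qquad \exp(2\pi i\alpha_i)=\gamma_it^{\ell_i}.\]
These arcs sweep out an open set as the constants $(\tau',b,a_i',\gamma_i)$ vary. We choose the constants very general. Then the arc lies in no proper $K_0$-subvariety of $\cM_{e,n}$, and
\[\widetilde m=(E',a_1',\dots,a_n',b)\in\cM_{e-1,n+1}\]
is generic over $K_0$.

The field of convergent Puiseux series in $t$ is algebraically closed and has infinite transcendence degree over $K_0$. So any field that contains $K(m)$ and defines $S$ has a $K_0$-embedding into it that sends $m$ to $m(t)$. This turns $P$ and $S$ into meromorphic families $P_t$ and $S_t$. For small $t\neq0$, they have the same dimensions as $P$ and $S$, and so do the projections to the abelian variety. The requirements of Definition~\ref{deftan} at a general point hold for $S_t$, and the covectors $\eta$ along $S_t$ span at most $w$ dimensions.

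Let $\Lambda_0$ be the limit of $\Lambda(P_t)$. The Chow point of the projective closure of $\Lambda(P)$ has a $K_0$-locus of dimension at most $c$, and this locus contains the Chow point of the limit. So $\Lambda_0$ is defined over a field $K'\supset K_0$ with $\trdeg(K'/K_0)\leq c$. It follows that
\begin{equation}\label{totaldef}
\df(\widetilde m/K')\leq c.
\end{equation}

\subsection{Choice of a component of the limit}
Let $\mathcal S\subset\BP(H)\times R$ be the closure of the union of the preimages of the $S_t$. Its central fiber has pure dimension $d$.

\begin{lemma}\label{horizontal}
Some component of the central fiber of $\mathcal S$ maps generically finitely to $\BP(H)\times E'$ and non-constantly to $E'$.
\end{lemma}
\begin{proof}
Let $d_1$ be the dimension of the image of $S$ in $E$, so that $1\leq d_1\leq e-1$. Let $\mathcal Z$ be the image of $\mathcal S$ in $R$. Each $\mathcal Z\cap R_j$ is empty or of pure dimension $d_1$, because $R_j$ is a Cartier divisor. By properness, they are not all empty.

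Suppose that no component of any $\mathcal Z\cap R_j$ maps generically finitely to $E'$. Then $\mathcal Z\cap R_j$ is the full preimage of a closed set $T_j\subset E'$ of dimension less than $d_1$. Intersecting with $R_j\cap R_{j+1}$ shows that $T_j=T_{j+1}$. Periodicity gives $T_{j+2\ell}=T_j+b$. So $T_0$ is a nonempty proper closed subset of $E'$ that is stable under translation by $b$. This is impossible, since $b$ generates a dense subgroup of $E'$.

So some component of some $\mathcal Z\cap R_j$ maps generically finitely to $E'$. Any component of the central fiber of $\mathcal S$ that dominates it has the required properties.
\end{proof}

Normalize $\mathcal S$, and work near a general point of this component. After taking a root of $t$, we obtain a $d$-dimensional polydisc $U$ and a family of general points of $S_t$, parametrized by $(t,\xi)\in\Delta\times U$, with these properties:
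\begin{itemize}
\item $s\in H-\{0\}$ and $z'\in\BC^{e-1}$ are holomorphic on $\Delta\times U$.
\item $x$ and the $\lambda_i$ are powers of $t$ times holomorphic units.
\item At $t=0$, the pair $(s,z')$ embeds $U$ in $\BP(H)\times E'$, and $z'$ is not constant.
\end{itemize}
We identify $U$ with its image, and shrink it when convenient.

\subsection{The leading Fourier coefficients}\label{leading}
Put $x_i=\gamma_it^{\ell_i}x$ and $\delta_i=\ord_tx_i$. Changing the lift of $a_i$ by the last period changes $\delta_i$ by $2\ell$, and changes $a_i'$ by $b$. This affects neither the genericity of $\widetilde m$ nor \eqref{totaldef}. So we may assume that $-\ell\leq\delta_i<\ell$. By \eqref{sidon}, the $\delta_i$ are distinct. Having fixed the lifts, scale $\lambda$ so that the least of the orders $\nu_i=\ord_t\lambda_i$ is zero.

Write $a_{ij}=a_i'+jb$. Then \eqref{FJ} gives
\begin{equation}\label{expansion}
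\lambda_i\,\theta_s(\tau,z+a_i)=\sum_{j\in\BZ}\lambda_it^{\ell j^2}x_i^j\,\theta_s(\tau',z'+a_{ij}).
\end{equation}
The coefficient $\lambda_it^{\ell j^2}x_i^j$ has order
\[\omega_{ij}=\nu_i+\ell j^2+\delta_ij\geq\nu_i.\]
Let $\lambda_{ij}$ be its leading coefficient, which is a unit on $U$. If $\bar x$ is the leading coefficient of $x$, then
\begin{equation}\label{monomial}
\lambda_{ij}=\lambda_{i0}(\gamma_i\bar x)^j.
\end{equation}
Let $\theta_{ij}$ denote the function $\theta_s(\tau',z'+a_{ij})$ of $(s,z')$. Let $I$ be the set of pairs $(i,j)$ with $\omega_{ij}=0$. Let $J$ be the set of pairs that minimize $\omega_{ij}$ subject to $j\neq0$. The leading terms of the equations $\theta_s(z+a_i)=0$ and $x\,\partial\Psi/\partial x=0$ give the following identities on $U$:
\begin{equation}\label{initial}
\sum_{j:\ \omega_{ij}=\nu_i}\lambda_{ij}\theta_{ij}=0\quad(1\leq i\leq n),\qquad\qquad
\sum_{(i,j)\in J}j\lambda_{ij}\theta_{ij}=0.
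\end{equation}
At most one $\delta_i$ equals $-\ell$. If one does, we renumber so that it is $\delta_1$. There are three cases, and in each we define a set $V$ of pairs.
\begin{enumerate}
\item[(1)] If $\delta_1=-\ell$ and $\nu_1=0$, let $V=\{(i,0):1\leq i\leq n\}\cup\{(1,1)\}$. Here $J=\{(1,1)\}$.
\item[(2)] If no $\delta_i$ equals $-\ell$, let $V=\{(i,0):1\leq i\leq n\}$.
\item[(3)] If $\delta_1=-\ell$ and $\nu_1>0$, let $V=\{(i,0):2\leq i\leq n\}$.
\end{enumerate}
In every case $I\subset V$, and \eqref{initial} shows that $\theta_{ij}$ vanishes on $U$ for all $(i,j)\in V$.

\subsection{The new tangency}
Let $P'$ be the $K'$-Zariski closure of the image of $U$ in $\BP(H)$.

\begin{lemma}\label{limitrel}
We have $\dim P'\leq\dim P$. At a general point of $U$, the point $s$ is smooth on $P'$, and $\sum_{I}\lambda_{ij}\,d\theta_{ij}=0$ on $P'\times E'$.
\end{lemma}
\begin{proof}
For $t\neq0$, the linear form $\tilde s\mapsto\sum_i\lambda_i\theta_{\tilde s}(\tau,z+a_i)$ on $H$ is conormal to $P_t$ at $s$. By \eqref{expansion}, it tends to
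\[\varphi:\ \tilde s\longmapsto\sum_{(i,j)\in I}\lambda_{ij}\theta_{\tilde s}(\tau',z'+a_{ij}).\]
So the $K'$-Zariski closure $\Lambda'$ of the pairs $(s,\varphi)$, for $\xi\in U$, lies in $\Lambda_0$. Hence $P'$ lies in the limit of the $P_t$, which bounds its dimension.

For very general $\xi$, the point $s$ is smooth on $P'$ and $\Lambda'\to P'$ is a submersion at $(s,\varphi)$. Also $\varphi(s)=0$. By \S\ref{conormal}, $\varphi$ kills the tangent space of the cone over $P'$. This is the relation along $P'$. The relation along $E'$ is the limit of $\partial\Psi/\partial z'=0$. Both extend by continuity to all points of $U$ at which $P'$ is smooth.
\end{proof}

Choose $I'\subset I$ minimal such that the $d\theta_{ij}$, for $(i,j)\in I'$, are dependent at a general point of $U$. Put $m'=(E',(a_{ij})_{(i,j)\in I'})$, and let $S'$ be the $K'(m')$-Zariski closure of $U$.

Call a set of pairs \emph{free} if the corresponding $a_{ij}$ are part of a basis of $\BZ a_1'\oplus\dots\oplus\BZ a_n'\oplus\BZ b$. The set $V$ is free. The tuple formed by $E'$ and the points of a free set is generic, and by \eqref{totaldef} it has defect at most $c$ over $K'$.

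\begin{proposition}\label{step}
The tuple $(m',K',P',S')$ is a tangency. Its invariants satisfy $e'=e-1$, $n'=|I'|$, $c'\leq c$ and $d'\geq d$. Moreover, one of the following holds.
\begin{enumerate}
\item[(a)] We are in case (1), and $I'=I=V$.
\item[(b)] We are in case (2), $I'=I=V$, and $J=\{(i,1),(l,-1)\}$ for some $i,l$. Neither $\theta_{i1}$ nor $\theta_{l,-1}$ vanishes identically on $U$.
\item[(c)] We are in case (3), $I'=I=V$, and $J=\{(1,1),(i,\varepsilon)\}$ for some $i\geq2$ and $\varepsilon=\pm1$. None of $\theta_{10}$, $\theta_{11}$, $\theta_{i\varepsilon}$ vanishes identically on $U$.
\item[(d)] There is a free set $V'\supsetneq I'$, with at least $n-1$ elements, such that $\theta_{ij}$ vanishes on $U$ for all $(i,j)\in V'$.
\end{enumerate}
\end{proposition}
\begin{proof}
The requirements of Definition~\ref{deftan} are locally closed conditions defined over $K'(m')$. They hold at a general point of $U$, so they hold at a general point of $S'$. The stated properties of the invariants follow from the construction.

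Assume that (d) fails. Then $I'=I=V$, so $\nu_i=0$ whenever $(i,0)\in V$. In case (1), this gives (a).

In the other two cases, $V$ remains free when we add any one pair $(i,\pm1)$. In case (3), it also remains free when we add $(1,0)$. So none of the corresponding $\theta_{ij}$ vanishes identically on $U$. For $(i,0)\in V$ we have $\omega_{i,\pm1}=\ell\pm\delta_i$, and one of these two numbers is at most $\ell$. All pairs with $|j|\geq2$ have order at least $2\ell$, and so does $(1,-1)$ in case (3). Since the $\delta_i$ are distinct, $J$ consists of at most one pair $(i,1)$ with $(i,0)\in V$, at most one pair $(l,-1)$ with $(l,0)\in V$, and possibly $(1,1)$ in case (3). By \eqref{initial}, $J$ has at least two elements. In case (2), this gives (b).

In case (3), the pairs $(i,1)$ and $(l,-1)$ have the same order only if $\delta_i+\delta_l=0$. But $\delta_1=-\ell$ gives $\delta_i+\delta_l\equiv\ell_i+\ell_l-2\ell_1$ modulo $2\ell$, which is nonzero by \eqref{sidon}. This gives (c).
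\end{proof}

\section{Intersections of translates on a generic abelian variety}\label{translates}

\subsection{Finiteness of singularities}

\begin{lemma}\label{finite}
Let $(E,a_1,\dots,a_n)$ be generic, and let $s\in\BP(H)$ be arbitrary. There are only finitely many $z\in E$ at which all the $\theta_s(z+a_i)$ vanish and have linearly dependent gradients. In particular, every divisor in $|M|$ has a finite singular locus, and every tangency has $1\leq d\leq\dim P$.
\end{lemma}
\begin{proof}
Suppose that there is a curve of such points. After passing to a minimal dependent subset of the $a_i$, we obtain a tangency in which $P$ is a point. In any such tangency, $S$ lies in a divisor of $E$, so Proposition~\ref{step} applies and produces another one. We eventually reach $e=1$. There a divisor is finite, while $S$ has positive dimension. This is a contradiction.

For the last assertion, the fibers of $S\to P$ are finite by what we have just proved.
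\end{proof}

\subsection{Independence of differentials}
The next lemma is in the spirit of the theorems on tangencies in \cite{De95}.

\begin{lemma}\label{zak}
Let $E$ be a simple abelian variety. Let $D_1,\dots,D_r$ be algebraically equivalent effective divisors with finite singular loci. Assume that $D_i-D_j$ has infinite order in $\Pic^0(E)$ for $i\neq j$. Then the set of points of $\bigcap D_i$ at which the differentials of the equations are dependent has dimension at most $r-1$.
\end{lemma}
\begin{proof}
Let $T$ be the set of pairs consisting of such a point and a relation $[\lambda_1:\dots:\lambda_r]$. It is closed in the bundle of lines in $\bigoplus\mathcal O(-D_i)$. We prove that $\dim T\leq r-1$ by induction on $r$. The case $r=1$ is a hypothesis.

Suppose that $r\geq2$ and that $T$ has a component $Z$ of dimension at least $r$. By induction, $Z$ meets each Cartier divisor $\{\lambda_i=0\}$ in dimension at most $r-2$. So it does not meet it at all. Hence $Z\to E$ is finite, and $\lambda_1/\lambda_2$ trivializes $\mathcal O(D_2-D_1)$ on $Z$. This bundle is therefore trivial on a smooth projective curve $C$ that maps non-constantly to $E$. Since $E$ is simple, $\Pic^0(E)\to\Pic^0(C)$ has finite kernel. This is a contradiction.
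\end{proof}

\begin{corollary}\label{indep}
In the setting of Lemma~\ref{zak}, let $Z\subset E$ be a subvariety of codimension $\kappa<\frac12\dim E$. Then at most $\kappa$ of the $D_i$ contain $Z$, and the differentials of those that do are independent at a general point of $Z$.
\end{corollary}
\begin{proof}
Since $\dim Z>\kappa$, any $\kappa+1$ or fewer of the $D_i$ that contain $Z$ have independent differentials at a general point of $Z$. These lie in the conormal space, which has dimension $\kappa$.
\end{proof}

\subsection{Translates by points of small defect}
In this subsection, $E\in\cM_e$ is generic and $L$ is a field containing $F(E)$.

\begin{lemma}\label{contain}
Let $\Sigma\subset\BP(H)\times E$ be a connected complex submanifold on which $z$ is not constant, and let $\Sigma_0$ be its $L$-Zariski closure. Suppose that $\theta_s(z+y_j)$ vanishes on $\Sigma$ for $j=1,\dots,r$. Then
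\[r\leq\dim\Sigma_0-\dim\Sigma+\frac2e\df\bigl((y_1,\dots,y_r)/L\bigr).\]
\end{lemma}
\begin{proof}
Put $L_j=L(y_1,\dots,y_j)$, and let $\Sigma_j$ be the $L_j$-Zariski closure of $\Sigma$. The inclusion $\Sigma_j\subset\Sigma_{j-1}$ is strict for at most $\dim\Sigma_0-\dim\Sigma$ values of $j$.

For any other $j$, the function $\theta_s(z+y_j)$ vanishes on $\Sigma_{j-1}$. So the $L_{j-1}$-locus $Z$ of $y_j$ lies in the divisor $\{y:\theta_s(z+y)=0\}$ for every $(s,z)\in\Sigma$. These divisors have finite singular loci by Lemma~\ref{finite}. Since $z$ is not constant, we can choose arbitrarily many of them with non-torsion differences. Corollary~\ref{indep} then gives $\df(y_j/L_{j-1})\geq e/2$. Now add the defects using \eqref{additive}.
\end{proof}

The second lemma supplies the poles promised in \S\ref{illus}.

\begin{lemma}\label{poles}
Let $\Sigma\subset\BP(H)\times E$ be a smooth locally closed $L$-subvariety on which $z$ is not constant. Let $a,a'\in E(L)$ and $y\in E$. On $\Sigma$, consider
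\[\theta_+=\theta_s(z+a+y),\qquad\theta_-=\theta_s(z+a'\pm y).\]
If the sign in $\theta_-$ is $+$, assume that $a-a'$ is not torsion. Put $\kappa=\df(y/L)$, and let $r\geq1$ be an integer with $2r+4\kappa<e$. Then there are $r$ points of $\Sigma$ at which $\theta_+=0$ and $\theta_-\neq0$, such that the $r$ values of $\nabla\theta_+$ are linearly independent.
\end{lemma}
\begin{proof}
Let $Z$ be the $L$-locus of $y$. The points of $Z$ for which the conclusion holds form a constructible set defined over $L$. So it suffices to show that this set contains a nonempty Euclidean open subset of $Z$.

For $\xi\in\Sigma$, let $D^\pm_\xi\subset E$ be the divisor of $\theta_\pm(\xi)$ as a function of $y$. Choose very general points $\xi_1,\dots,\xi_{r+\kappa}$. The $2(r+\kappa)$ divisors $D_{\xi_i}^\pm$ satisfy the hypotheses of Lemma~\ref{zak}. They are ample, so $Z\cap\bigcap_iD^+_{\xi_i}$ has a component $Z'$ of codimension at most $r+2\kappa<e/2$ in $E$.

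By Corollary~\ref{indep}, at most $\kappa$ of the $D^-_{\xi_i}$ contain $Z'$. Renumber so that those with $i\leq r$ do not. By the same corollary, the conclusion holds for a general $y_0\in Z'$, with the points $\xi_1,\dots,\xi_r$. The corollary also shows that $Z'$ does not lie in all of the $D^+_\xi$. So, for $y=y_0$, the function $\theta_+$ is not identically zero on $\Sigma$. By Hurwitz's theorem, it has a zero near each $\xi_i$ for all $y$ near $y_0$. The remaining conditions are open.
\end{proof}

\section{Proof of the main estimate}\label{count}

\subsection{The effect of one degeneration}
In the situation of Proposition~\ref{step}, put
\[\rho=(d'-d)+\frac{2(c-c')}{e'},\qquad\Phi=w+2c,\qquad\Phi'=w'+2c'.\]

\begin{proposition}\label{onestep}
If $\rho\geq1$, then $n'\geq n+1-3\rho$. If $\rho<1$, then one of the following holds:
\begin{enumerate}
\item[(i)] $n'=n+1$ and $\Phi'\leq\Phi$;
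\item[(ii)] $n'\geq n-1$ and $\Phi'\leq\Phi-(e'/2-1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
In alternative (d), apply Lemma~\ref{contain} to $U$, the field $K'(m')$, and the points indexed by $V'-I'$. Their defect is at most $c-c'$, by \eqref{additive}. We get $1\leq|V'-I'|\leq\rho$. Hence $n'\geq n-1-\rho\geq n+1-3\rho$. In the other alternatives $n'\geq n-1$. This proves the first assertion.

Now assume that $\rho<1$. Then (a), (b) or (c) holds, and $d'=d$. So we may assume that $U$ is open in $S'$. Since $I'=I$, the relation of the new tangency is given on $U$ by the $\lambda_{ij}$.

For each $t\neq0$, the coordinates of $\eta$ are functions on $U$ that span at most $w$ dimensions. Divide each by a power of $t$ that leaves it holomorphic, and set $t=0$. The resulting functions again span at most $w$ dimensions. By \eqref{expansion}, the derivatives of $\Psi$ in $\tau'$, $a_i'$ and $b$ yield functions whose span contains the coordinates of the new covector $\eta'$. Those coordinates span a space $W'$ of dimension $w'$. Thus $w'\leq w$, which proves (i) in alternative (a).

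In (b) and (c) we find more functions. Let $v\in\BC^{e'}$.

\emph{Alternative (b).} Put $\theta_+=\theta_{i1}$, $\theta_-=\theta_{l,-1}$, $y=b$ and $L=K'(m')$. By \eqref{initial}, we have $\lambda_{i1}\theta_+=\lambda_{l,-1}\theta_-$. Call this function $\mu$. The derivative of $\Psi$ in $b$ along $v$, divided by $t^{\omega_{i1}}$, tends to
\begin{equation}\label{Gv}
G_v=\mu\left(\frac{\partial_v\theta_+}{\theta_+}-\frac{\partial_v\theta_-}{\theta_-}\right).
\end{equation}
By \eqref{monomial}, $\mu^2=\chi\theta_+\theta_-$, where $\chi$ is a nonzero constant times $\lambda_{i0}\lambda_{l0}$.

\emph{Alternative (c).} Let $(\theta_+,\theta_-)$ be $(\theta_{11},\theta_{10})$ if $\varepsilon=1$, and $(\theta_{10},\theta_{11})$ if $\varepsilon=-1$. Put $y=a_1'$ and $L=K'(m',b)$. By \eqref{initial}, we have
\[\lambda_{11}\theta_{11}=-\lambda_{10}\theta_{10}=-\varepsilon\lambda_{i\varepsilon}\theta_{i\varepsilon}.\]
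The derivative of $\Psi$ in $a_1'$ along $v$, divided by $t^{\nu_1}$, tends to the function \eqref{Gv} with $\mu=\varepsilon\lambda_{11}\theta_{11}$. By \eqref{monomial}, $\gamma_1\bar x=-\theta_{10}/\theta_{11}$. Hence $\mu^2=\chi\theta_-^2/\theta_+^2$, where $\chi$ is a nonzero constant times $\lambda_{i0}^2\theta_{i\varepsilon}^2$.

In both alternatives, $W'$ and the $G_v$ together span at most $w$ dimensions, and $\kappa=\df(y/L)$ is at most $c-c'$. Let $\Sigma\subset S'$ be the open set of smooth points at which the requirements of Definition~\ref{deftan} hold and, in (c), at which $\theta_{i\varepsilon}\neq0$. It is defined over $L$.

Suppose that $G_v$ equals some $\psi\in W'$ on $U$. Squaring gives
\begin{equation}\label{squared}
\chi\,(\theta_-\partial_v\theta_+-\theta_+\partial_v\theta_-)^2=
\begin{cases}\psi^2\theta_+\theta_-&\text{in (b)},\\ \psi^2\theta_+^4&\text{in (c)}.\end{cases}
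\end{equation}
Consider the manifold of triples $(s,z',\lambda)\in H\times\BC^{e'}\times\BC^{I'}$ in which $(s,z')$ lifts a point of $\Sigma$ and $\lambda$ is a nonzero relation there. Both sides of \eqref{squared} are holomorphic on it, and $\chi$ has no zeros. The two sides are homogeneous of the same degrees in $s$ and in $\lambda$. So \eqref{squared} holds on an open subset, and hence on a connected component. That component maps onto $\Sigma$. We conclude that $\partial_v\theta_+=0$ at every point of $\Sigma$ where $\theta_+=0$ and $\theta_-\neq0$.

Let $r=\lceil e'/2\rceil-1-2\kappa$. If $r\geq1$, Lemma~\ref{poles} shows that the subspace $\{v:G_v\in W'\}$ has codimension at least $r$. (In (c), the difference $a-a'$ in that lemma is $\pm b$, which is not torsion.) Thus $w\geq w'+r$, and this also holds if $r\leq0$. Therefore
\[\Phi-\Phi'\geq r+2\kappa\geq e'/2-1.\qedhere\]
\end{proof}

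\subsection{Iteration}
\begin{proof}[Proof of Theorem~\ref{estimate}]
Apply Proposition~\ref{step} repeatedly until the dimension is $f$. This is possible because $1\leq d\leq h\leq f$ at every stage, by Lemma~\ref{finite}. There are $e-f$ steps. Since $d$ never decreases and $c$ never increases,
\[\sum\rho\leq h-1+\beta.\]

So at most $h-1+\beta$ steps have $\rho\geq1$. They divide the other steps into at most $h+\beta$ consecutive runs. Within a run, $\Phi$ never increases. From the start of a run to its end, $w$ falls by at most $c_0$, by Lemma~\ref{wc}. Over all runs together, $2c$ falls by at most $2c_0$. Each step of type (ii) lowers $\Phi$ by at least $f/2-1$. Hence the number of steps of type (ii) is at most
\[\frac{(h+\beta+2)c_0}{f/2-1}=\beta(h+\beta+2).\]
By Proposition~\ref{onestep}, the number $n_f$ of points in the last tangency satisfies
\[n_f\geq1+(e-f)-2\beta(h+\beta+2)-3(h-1+\beta).\]

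On the other hand, apply Lemma~\ref{contain} to the last tangency, with $\Sigma$ the smooth locus of $S$, with $y_j=a_j$, and with $L=K(E)$. Here $\Sigma_0\subset P\times E$, so
\[n_f\leq f+h-1+\beta.\]
Comparing the two inequalities proves the theorem.
\end{proof}

\section{Application to the Andreotti--Mayer loci}\label{final}

\subsection{The tangency attached to a non-simple abelian variety}\label{split}
Let $(A,\Theta)\in\cA_g$ contain an abelian subvariety $X$ of dimension $h\leq g/2$ and type $(1,\dots,1,p)$. Its complement $Y$ also has type $(1,\dots,1,p)$. The kernel $\Gamma$ of $X\times Y\to A$ is the graph of an isomorphism between the kernels of the two polarizations; see \cite[\S9]{De88} and \cite[\S12.1]{BL}.

Regard $X$ and $Y$ as points of $\cM_h$ and $\cM_{g-h}$. After a translation, the pullback of $\Theta$ is the divisor of a section of $M\boxtimes M$, that is, of a tensor in $H\otimes H$. We write its equation as
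\[\theta_{s(x)}(y)=0,\qquad(x,y)\in X\times Y.\]
The tensor is an eigenvector for $\Gamma$. The eigenspaces are lines, since they are spaces of sections of principal polarizations. By \S\ref{moduli}, the tensor therefore has algebraic coordinates up to a scalar. So the rational map $s:X\dashrightarrow\BP(H)$ is defined over $K=F(X)$.

\begin{lemma}\label{totangency}
Suppose that $Y$ is generic. Suppose that the preimage of $\Sing\Theta$ in $X\times Y$ contains a holomorphic disc on which $s(x)$ is not identically zero and $y$ is not constant. Then there is a tangency with $e=g-h$, $\dim P\leq h$ and $c=\df(Y/K)\leq h(h+1)/2$.
\end{lemma}
\begin{proof}
Let $X_0$ be the $K$-Zariski closure of the projection of the disc to $X$, and let $P$ be the closure of $s(X_0)$. At a very general point of the disc, $s(x)$ is smooth on $P$ and $X_0\dashrightarrow P$ is a submersion. So $\theta_s(y)$ and its differential on $P\times Y$ vanish at $(s(x),y)$. Choose $a_1\in Y$ generic over $K(Y)$, put $m=(Y,a_1)$, and let $S$ be the Zariski closure of the points $(s(x),y-a_1)$. This is a tangency with $n=1$. Finally, $\df(Y/K)\leq\trdeg(K/F)\leq\dim\cM_h$, because $Y$ is generic.
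\end{proof}

\subsection{Finding a generic factor}
A point of $\cA_g$ is \emph{Hodge generic} if its Mumford--Tate group is $\mathrm{GSp}_{2g}$. A subvariety is Hodge generic if its very general point is. Let $\pi:\Sieg_g\to\cA_g$ be the quotient map. We use the Ax--Schanuel theorem in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{MPT}}]\label{AS}
Let $N\subset\cA_g$ and $D\subset\Sieg_g$ be algebraic subvarieties. Let $C$ be an analytic component of $D\cap\pi^{-1}(N)$ with $\dim C>\dim D-\codim N$. Then $\pi(C)$ lies in a proper weakly special subvariety of $\cA_g$.
\end{theorem}

Since $\mathrm{PGSp}_{2g}$ is simple, a proper weakly special subvariety through a Hodge generic point is that point alone. The intersection argument in the next proof follows \cite{ES,KU,GMST}.

\begin{proposition}\label{hecke}
Let $1\leq h\leq g/2$, and let $N\subset N_{g,1}$ be a Hodge generic subvariety of codimension at most $h(h+1)/2$. Then, for some $p$, there is a tangency with $e=g-h$, $\dim P\leq h$ and $c\leq h(h+1)/2$.
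\end{proposition}
\begin{proof}
Take a very general $\tau_0\in\pi^{-1}(N)$, and a smooth branch $\widetilde N$ of $\pi^{-1}(N)$ through it. By generic smoothness, there is a holomorphic family of immersed discs $\zeta_\tau:\Delta\to\BC^g$, for $\tau\in\widetilde N$, that map to $\Sing\Theta_\tau$. Decompose $\BC^g=V_X\oplus V_Y$ orthogonally for the polarization of $\tau_0$, with $V_Y$ general of dimension $g-h$. Then, for $\tau=\tau_0$,
\begin{equation}\label{opencond}
\zeta_\tau(0)+V_Y\ \text{does not map into}\ \Theta_\tau,\qquad\text{and}\qquad\zeta_\tau'(0)\notin V_X.
\end{equation}

View $\Sieg_g$ as the space of compatible complex structures on the symplectic space $\BR^{2g}$. Let $W\subset\BR^{2g}$ be a symplectic subspace of dimension $2h$, and let $\mathsf J$ be a compatible complex structure on $W^\perp$. The structures that preserve $W$ and induce $\mathsf J$ on $W^\perp$ form an algebraic subvariety $D(W,\mathsf J)\simeq\Sieg_h$. The decomposition $V_X\oplus V_Y$ gives a pair $(W_0,\mathsf J_0)$ with $\tau_0\in D(W_0,\mathsf J_0)$.

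The expected dimension of $D(W_0,\mathsf J_0)\cap\widetilde N$ is nonnegative, and $\tau_0$ is Hodge generic. By Theorem~\ref{AS}, the intersection has the expected dimension at $\tau_0$. So $\widetilde N$ meets a general slice of $D(W_0,\mathsf J_0)$ through $\tau_0$, of complementary dimension, in an isolated point. The local intersection number is positive. Therefore $D(W,\mathsf J)$ meets $\widetilde N$ near $\tau_0$ for all $(W,\mathsf J)$ near $(W_0,\mathsf J_0)$.

By Lemma~\ref{density}, we may take $W$ rational, with $W\cap\BZ^{2g}$ of type $(1,\dots,1,p)$ for some $p$. We then take $\mathsf J$ such that the abelian variety $Y$ that it defines is generic. A point of intersection is an abelian variety as in \S\ref{split}. The conditions \eqref{opencond} are open, so they still hold. They give the hypotheses of Lemma~\ref{totangency}.
\end{proof}

\subsection{Proofs of the two theorems}

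\begin{proof}[Proof of Theorem~\ref{thmB}]
Put $\gamma=g^{1/3}>17$. If $N$ is not Hodge generic, then $\codim N\geq g^2/4$ by Lemma~\ref{special}, and we are done. Suppose that $N$ is Hodge generic, of codimension at most $\gamma^4/17$. Put
\[h=\Bigl\lceil\sqrt{2/17}\,\gamma^2\Bigr\rceil,\qquad c_0=\frac{h(h+1)}2\geq\frac{\gamma^4}{17},\qquad f=\Bigl\lceil\frac g4\Bigr\rceil+2.\]
Then $h+1\leq0.35\gamma^2$ and $h\leq f\leq g-h$. Also $\beta\leq4h(h+1)/g\leq0.49\gamma$. Apply Theorem~\ref{estimate} to the tangency given by Proposition~\ref{hecke}. Since $2f\leq g/2+11/2$, we obtain
\[\frac{\gamma^3}2\leq5h+2\beta(h+\beta+4)+\frac12\leq0.343\gamma^3+2.24\gamma^2+4\gamma<0.49\gamma^3.\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
We saw in \S\ref{illus} that $\cA_1\times\cA_{g-1}\subset N_{g,k}\subset N_{g,1}$. Let $N$ be a component of $N_{g,k}$ of codimension at most $g-1$. By Theorem~\ref{thmB}, its very general member is not simple. The abelian varieties that have an abelian subvariety of dimension $h$ and of a given type form a closed set of codimension $h(g-h)$. So $N$ is a component of the locus of those that contain an elliptic curve $X$ of some degree $p$. We must show that $p=1$.

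Suppose that $p\geq2$. Take a very general member of $N$, and use the notation of \S\ref{split}. The pair $(X,Y)$ is very general, so $\df(Y/K)=0$. The span of the $s(x)$ is stable under the second projection of $\Gamma$, so it is all of $H$ by irreducibility. Hence $s$ is given by a complete linear system of degree $p$ on $X$, and it never vanishes.

Let $C$ be a curve in the preimage of $\Sing\Theta$ in $X\times Y$. If $y$ is not constant on $C$, then Lemma~\ref{totangency} gives a tangency with $\dim P\leq1$ and $c=0$. Theorem~\ref{estimate} with $f=3$ then gives $g-1\leq5$, which is false. So $C=X\times\{y\}$, and every $\theta_s$ is singular at $y$. Take $s$ to be the indicator function of $0$. After a linear change of variables, $\theta_s$ is the Riemann theta function of a very general point of $\cA_{g-1}$. Its divisor is smooth by \cite{AM}. This is a contradiction.
\end{proof}

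\appendix
\section{Symplectic lattices and Hodge groups}

\begin{lemma}\label{density}
Let $1\leq h\leq g$. Consider the rational symplectic subspaces $W\subset\BR^{2g}$ of dimension $2h$ such that $W\cap\BZ^{2g}$ has type $(1,\dots,1,p)$ for some $p$. They are dense in the Grassmannian.
\end{lemma}
\begin{proof}
For $h=1$ there is no condition on the type, so let $h\geq2$. For a tuple $v=(v_1,\dots,v_{2h})$ of vectors, let $Q_{ij}(v)$ be the Pfaffian of the Gram matrix with $v_i$ and $v_j$ omitted. If $v$ is a basis of a lattice of type $(d_1,\dots,d_h)$, then the greatest common divisor of the $Q_{ij}(v)$ is $d_1\cdots d_{h-1}$. Saturating the lattice replaces this number by one of its divisors. So it suffices to find, in any nonempty open cone of tuples, an integral tuple at which the $Q_{ij}$ have no common divisor.

The polynomial $Q_{ij}$ does not involve $v_i$. So the $Q_{ij}$ have no nonconstant common factor, and their common zero set has codimension at least two. Let $v^0$ be a basis of a unimodular sublattice of rank $2h$. For a general integral $v$ in the cone, the complex line $v^0+tv$ misses the common zero set. Hence the ideal of $\BZ[t]$ generated by the $Q_{ij}(v^0+tv)$ contains an integer $r\geq1$.

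Let $t$ be a large multiple of $r$, so that $v^0+tv$ lies in the cone. A prime dividing all the $Q_{ij}(v^0+tv)$ would divide $r$, hence $t$, and hence all the $Q_{ij}(v^0)$. There is no such prime.
\end{proof}

The last lemma is a standard consequence of the classification of endomorphism algebras and of simple groups.

\begin{lemma}\label{special}
Let $g\geq100$. Let $N\subset\cA_g$ be a subvariety that is not Hodge generic and whose very general member $A$ is simple. Then $\dim N\leq g(g+2)/4$, and so $\codim N\geq g^2/4$.
\end{lemma}
\begin{proof}
If $\operatorname{End}(A)\neq\BZ$, this follows from the dimensions of Shimura's families \cite[Ch.~9]{BL}. The largest possible value, $g(g+2)/4$, belongs to real quadratic multiplication.

Assume that $\operatorname{End}(A)=\BZ$. The complexified Hodge group is then semisimple and acts irreducibly on $H^1(A,\BC)$. So this representation is a tensor product $\bigotimes V_i$ over the simple factors $G_i$. The Hodge decomposition has only two weights, so it is induced from one factor, say $G_1$. Therefore
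\[\dim N\leq\dim\operatorname{Lie}(G_1)^{-1,1}\leq\min\bigl(\tfrac14(\dim V_1)^2,\ \tfrac12\dim G_1\bigr).\]
Suppose that $\dim N>g^2/4$. Then $\dim V_1>g$, so there is only one factor. Also $\dim G_1>g^2/2$, so $G_1$ is classical of rank $r>g/3$. Its nontrivial irreducible representations, other than the standard one and its dual, have dimension at least $r(r+1)/2>2g$. So $V_1$ is the standard representation or its dual. Since $V_1$ is symplectic, $G_1=\mathrm{Sp}_{2g}$. Then $N$ is Hodge generic, contrary to the hypothesis.
\end{proof}

\end{document}
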